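\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathrsfs,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\module}{\mathscr{L}}
\newcommand{\dlog}{d\log}
\newcommand{\red}{\mathrm{red}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title[Four-Manifolds without Generalized Complex Structures]
{Almost Complex Four-Manifolds\\ without Generalized Complex Structures}
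\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Generalized complex manifolds are modelled locally on symplectic forms and on
Maurer-Cartan elements on complex manifolds. All of them are almost complex. We
show that the converse fails. We first extend Taubes' inequality for minimal
symplectic four-manifolds: if a closed four-manifold without smooth
$(-1)$-spheres carries a generalized complex structure of nonconstant type, with
canonical line bundle $\module$, then $2\chi+3\sigma\geq c_1(\module)^2$. The
type-change locus may be singular and nonreduced. We deduce that the connected
sum of a fake projective plane and $S^1\times S^3$ is almost complex, while no
smooth closed manifold of its homotopy type admits a generalized complex
structure, twisted or not.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Generalized complex structures, introduced by Hitchin and Gualtieri
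\cite{Hitchin,Gualtieri}, place symplectic manifolds, complex manifolds and the
semi-classical limits of their noncommutative deformations in a single
framework. On a complex manifold $\boldsymbol X$, these semi-classical limits are
solutions $H$ of a Maurer-Cartan equation
\[ \bar\partial H+\tfrac12[H,H]=0 .\]
Chen-Sti\'enon-Xu \cite{CSX} studied them under the name of extended Poisson
structures. They described when $H$ defines a generalized complex structure, and
they identified the canonical bundle of $\boldsymbol X$ with a square root
$\module$ of the Evens-Lu-Weinstein module of the associated Lie algebroid. By a
theorem of Bailey \cite{Bailey}, every generalized complex structure is locally
the product of such a structure with a symplectic one. The line bundle $\module$
still exists globally, although the complex manifold $\boldsymbol X$ need not.

Which closed manifolds can be assembled from these local models? They must be
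almost complex \cite{Gualtieri}, and it is a basic question of the subject
whether this suffices. In dimension four, the existence of complex and of
symplectic structures is severely restricted by the work of Kodaira and Taubes.
Generalized complex structures escape these restrictions by changing type along
a curve. Cavalcanti-Gualtieri \cite{CG1,CG2} proved that
$m\CP^2\#n\overline{\CP}{}^2$ is generalized complex as soon as it is almost
complex, and many other examples were found by Torres, Goto-Hayano and
Cavalcanti-Klaasse-Witte \cite{Torres,GH,CKW}. Topological constraints are known
for stable structures, whose type-change locus is cut out transversally
\cite{CG3}. To our knowledge, however, no almost complex manifold has been shown
to admit no generalized complex structure at all.

In this paper, we answer the question in the negative. The obstruction is an
inequality. Let $M$ be a closed generalized complex four-manifold of nonconstant
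type. We prove (Theorem~\ref{thm:main}) that $M$ contains $e\geq0$ disjoint
smooth spheres of self-intersection $-1$ such that
\[ 2\chi(M)+3\sigma(M)+e\ \geq\ c_1(\module)^2 .\]
Nothing is assumed about the type-change locus or about $b^+(M)$. For a
symplectic structure, $\module$ is trivial, and the corresponding inequality is
the theorem of Taubes and Liu \cite{T3,Liu}. For a small extended Poisson
structure on a complex surface, equality holds with $e=0$. We then show
(Theorem~\ref{thm:none}) that, if $P$ is a fake projective plane, every closed
smooth manifold homotopy equivalent to
\[ \overline P\ \#\ (S^1\times S^3) \]
is almost complex and has no generalized complex structure, of either parity and
for any twisting. The same holds for infinitely many other homotopy types.

The proof rests on a description of the ends of the symplectic locus
$(M\setminus D,\omega)$. After some local modifications, each end either fibers
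in symplectic tori or is weakly convex. Near $D$, the form $\omega$ is the
imaginary part of a meromorphic $2$-form, and rotating the phase of this form
deforms the contact structure of a convex end into its conjugate. Hence
\emph{both} $\omega$ and $-\omega$ can be closed off by the same concave caps.
This gives two symplectic forms on one closed manifold, which Taubes' theorems
allow us to compare. The idea of detecting isotopies of contact structures by the
basic classes of a capped manifold is due to Lisca-Mati\'c \cite{LM}; see also
\cite{KM}. Our caps follow Eliashberg, Etnyre and Etnyre-Honda
\cite{Eliashberg,Etnyre,EH}.

Note that our examples have infinite fundamental group. We do not know a simply
connected one. An example of dimension at least six would in particular be an
almost complex manifold with no complex structure, and the present method does
not address that problem.

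\section{Preliminaries}

Unless they are said to have boundary, the four-manifolds $M$ and $X$ below are
smooth, closed and connected. We identify $H_2$ with $H^2$ by Poincar\'e duality
and work modulo torsion.

\subsection{Generalized complex four-manifolds}

We use the description by pure spinors \cite{Gualtieri}. A \textbf{generalized
complex structure} on a four-manifold $M$, twisted by a closed real $3$-form
$\Phi$, is a line subbundle $\module\subset\wedge^\bullet T^*_\CC M$ with two
properties. First, each fiber is generated by a form $e^{B+i\omega}\wedge\zeta$,
where $B,\omega$ are real $2$-forms and $\zeta$ is a decomposable $j$-form with
$\omega^{2-j}\wedge\zeta\wedge\bar\zeta\neq0$. Second, each local generator
$\rho$ satisfies
\begin{equation}\label{eq:int}
d\rho+\Phi\wedge\rho=\iota_V\rho+\xi\wedge\rho
\end{equation}
for some complex vector field $V$ and $1$-form $\xi$. The integer $j$ is the
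\textbf{type}. Its parity is constant, so either $j=1$ everywhere (the odd case)
or $j\in\{0,2\}$ everywhere (the even case).

In the even case, the component of degree zero defines a section of $\module^*$,
whose zero set $D$ is the locus of type $2$. On $M\setminus D$, the bundle
$\module$ is generated by $e^\Sigma$ for a unique complex $2$-form $\Sigma$, and
\[ \omega=\im\Sigma \]
is symplectic. We orient $M$ by $\omega^2$ on $M\setminus D$ and by
$\zeta\wedge\bar\zeta$ on $D$. If $D=M$, then $M$ is a complex surface.

\begin{ex}\label{ex:MC}
Let $H$ be an extended Poisson structure on a compact complex surface
$\boldsymbol X$. If $\overline H{}^\sharp H^\sharp-\mathrm{id}$ is invertible,
its graph is a generalized complex structure \cite[Section~3.2]{CSX}. The bundle
$\module$ is obtained from $\wedge^2(T^{1,0}\boldsymbol X)^*$ by exponentiating
the Clifford action of $H$. Thus $c_1(\module)^2=2\chi+3\sigma$ for the complex
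orientation. If $H=f\,\partial_z\wedge\partial_w$ is a holomorphic Poisson
structure, then $\module$ is generated by $f+dz\wedge dw$, up to a sign
convention.
\end{ex}

These Maurer-Cartan elements are the local models in general.

\begin{thm}[\cite{Bailey}]\label{thm:Bailey}
Near each point of $D$, there are smooth complex coordinates $(z,w)$, a
holomorphic function $f(z,w)$ and a smooth real $2$-form $B$ such that $\module$
is generated by $e^B\wedge(f+dz\wedge dw)$.
\end{thm}

The twisting is locally exact and is absorbed in $B$. We call $(z,w)$ a
\textbf{Poisson chart}. By analytic continuation in these charts, the interior of
$D$ is closed. Hence, if the type is not constant, no $f$ vanishes identically
and
\begin{equation}\label{eq:Sigma}
\Sigma=\frac{dz\wedge dw}{f}+B .
\end{equation}
We then say that the structure is \textbf{type-changing}. Conversely, a form
$\Sigma$ on $M\setminus D$ which has symplectic imaginary part and satisfies
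Eq.~\eqref{eq:Sigma} near each point of $D$ defines such a structure, twisted by
$-d\Sigma$.

On the overlap of two Poisson charts, the generators differ by a smooth nowhere
vanishing function $g$. Therefore
\begin{equation}\label{eq:overlap}
f'=gf,\qquad\text{and}\qquad dz'\wedge dw'=g\,dz\wedge dw
\quad\text{at the points of }D .
\end{equation}
So the charts induce the same complex structure on $TM|_D$. They make $D$ a
compact complex curve with multiplicities, the \textbf{type-change divisor}, and
$[D]=-c_1(\module)$. We write $D_\red$ for the underlying reduced curve.

\subsection{Symplectic four-manifolds}

Let $(X,\Omega)$ be a symplectic four-manifold with canonical class $K$. An
\textbf{exceptional class} is the class $E$ of an embedded symplectic sphere of
self-intersection $-1$; it satisfies $K\cdot E=-1$. Its Gromov-Witten invariant
is $1$. Thus $E$ is represented by a connected union of $J$-holomorphic spheres
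whenever $J$ is tamed by a symplectic form deformation equivalent to $\Omega$
\cite{MS}. A \textbf{basic class} is the first Chern class of a spin$^c$ structure
with nonzero Seiberg-Witten invariant. This notion depends only on the oriented
smooth manifold.

\begin{thm}[Taubes \cite{T1,T2,T3}]\label{thm:Taubes}
Assume that $b^+(X)>1$.
\begin{enumerate}
\item The class $K$ is basic, and $X$ has Seiberg-Witten simple type.
\item Every basic class $\kappa$ satisfies
$\abs{\kappa\cdot[\Omega]}\leq K\cdot[\Omega]$.
\item For every basic class $\kappa$ and compatible almost complex structure $J$,
the class $\frac12(K-\kappa)$ is a sum, possibly empty, of classes of irreducible
$J$-holomorphic curves.
\end{enumerate}
\end{thm}

The following standard consequence will be needed.

\begin{lem}\label{lem:basic}
Let $b^+(X)>1$, let $\kappa$ be a basic class, and set $A=\frac12(K-\kappa)$.
There are pairwise orthogonal exceptional classes $E_1,\dots,E_e$, with $e\geq0$,
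such that $A^2\geq-e$, $A\cdot E_i=-1$, and each $\kappa+2E_i$ is basic.
\end{lem}

\begin{proof}
Write $X$ as a blow-up of a minimal symplectic manifold $X_0$, with exceptional
classes $E_1,\dots,E_l$, so that $K=K_0+\sum E_i$. By the blow-up formula for
manifolds of simple type \cite{FS}, the basic classes of $X$ are exactly the
classes $\kappa_0+\sum\pm E_i$ with $\kappa_0$ basic on $X_0$. After renumbering,
\[ A=\tfrac12(K_0-\kappa_0)+E_1+\dots+E_e .\]
For generic $J$ on $X_0$, an irreducible curve $C$ of geometric genus $g$
satisfies $K_0\cdot C\leq g-1$. By adjunction, $C^2\geq g-1$, with equality only
if $C$ is embedded. Minimality gives $C^2\geq0$. Hence $(K_0-\kappa_0)^2\geq0$ by
Theorem~\ref{thm:Taubes}(c) and positivity of intersections.
\end{proof}

\section{The type-change divisor}

Throughout this section, $M$ carries a type-changing generalized complex
structure.

\subsection{Logarithmic asymptotics}\label{sec:log}

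In a Poisson chart where $D_\red$ is $\{z=0\}$ or $\{zw=0\}$, we use the
\textbf{logarithmic metric}
\[ \abs{\dlog z}^2+\abs{dw}^2\qquad\text{or}\qquad
\abs{\dlog z}^2+\abs{\dlog w}^2 ,\]
respectively. The symbols $O$ and $o$ refer to this metric, as the point tends to
$D$. Smooth forms are $O(1)$. Near a smooth point of $D_\red$, a smooth form
whose pullback to $D_\red$ vanishes is $O(\abs z)$.

Consider two such charts at a smooth point. By Eq.~\eqref{eq:overlap}, the Taylor
expansion of $z'$ in $z,\bar z$ begins with $A(w)z$, where $A$ is smooth and
nowhere zero, and that of $w'$ begins with a holomorphic function $b(w)$. Hence
\[ \dlog z'=\dlog z+\dlog A+O(\abs z),\qquad dw'=b'(w)\,dw+O(\abs z) .\]
It follows that the two logarithmic metrics are locally uniformly equivalent, and
that
\begin{equation}\label{eq:Euler}
z'\partial_{z'}=z\partial_z+O(\abs z) .
\end{equation}

Let $S$ be an irreducible component of multiplicity one. By
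Eq.~\eqref{eq:Euler}, the limit of $\iota_{z\partial_z}\Sigma$ along $S$ is a
well defined $1$-form $\varpi$, the \textbf{residue} of $\Sigma$. It is
holomorphic and nowhere zero away from the singular points of $D_\red$. At a node
whose other branch has multiplicity $m$, it has a pole of order $m$.

\subsection{Reduction to normal crossings}

\begin{defn}
A \textbf{tail} of $D$ is a smooth rational component of multiplicity one which
meets the rest of $D$ at a single node, the other branch having multiplicity two.
A connected component of $D$ is called \textbf{elliptic} if it is a smooth curve
of genus one and multiplicity one. It is called \textbf{multiple} if it has
normal crossings and all of its irreducible components of multiplicity one are
tails.
\end{defn}

The blow-up used below is that of \cite{CG2}. The smoothing of nodes of stable
structures appears in \cite{CKW}; we give a direct local construction.

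\begin{prop}\label{prop:reduce}
By blowing up finitely many points and modifying $\Sigma$ near finitely many
nodes, one obtains a type-changing structure for which every connected component
of $D$ is elliptic or multiple. All the exceptional curves lie in multiple
components, and the number $2\chi+3\sigma-D^2$ is unchanged.
\end{prop}

\begin{proof}
Blow up, in a Poisson chart, a point where $D_\red$ does not have normal
crossings. The vanishing order $\mu$ of $f$ there is at least two. The pullback
of $dz\wedge dw$ vanishes simply along the exceptional curve $E$. So the pullback
of $\Sigma$ is again of the form \eqref{eq:Sigma}, and the new divisor is the
pullback of $D$ minus $E$. It contains $E$ with multiplicity $\mu-1\geq1$. Both
$D^2$ and $2\chi+3\sigma$ decrease by one. By embedded resolution of plane
curves, finitely many such steps give a divisor with normal crossings.

Let $S$ be an irreducible component of multiplicity one and geometric genus $g$.
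The orders of the poles of $\varpi$ on its normalization add up to $2-2g$. Thus
$S$ is an elliptic connected component, or a tail, or a rational curve on which
$\varpi$ has two simple poles. In the last case, the neighbors of $S$ are of the
same kind, and the connected component of $S$ is a reduced cycle.

Such a cycle contains no exceptional curve. Otherwise, the last blow-up producing
one would be centered at a double point of a reduced divisor which is not a node,
that is, at a singularity $z^2=w^n$ with $n\geq3$. The strict transform is then
tangent to the exceptional curve or singular on it, so the result does not have
normal crossings.

It remains to smooth the nodes of the cycles. At such a node,
$\Sigma-B=F(z,w)\,\dlog z\wedge\dlog w$ with $F$ holomorphic and $c=F(0)\neq0$.
The form $(F-c)\,\dlog z\wedge\dlog w$ has a logarithmic primitive, so Moser's
argument reduces us to $F=c$. Rescaling, we may work on the ball of radius $2$.
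Let $\tau$ be a cutoff function equal to $1$ on the unit ball and supported in
the ball of radius $3/2$. Put $t=zw$ and, for small $\epsilon>0$,
\[ \Sigma_1=c\,\dlog z\wedge\dlog(t-\epsilon\tau),\qquad
\Sigma_2=-c\,\dlog w\wedge\dlog(t-\epsilon\tau) .\]
Both forms equal $c\,dz\wedge dw/(zw-\epsilon)$ on the unit ball, and $\Sigma-B$
outside the support of $\tau$. Let $Z$ be the part of the shell between the radii
$1/2$ and $2$ where $\abs z/3<\abs w<3\abs z$. On $Z$, the function $\abs t$ is
bounded below, and $\Sigma_2-\Sigma_1=c\,d\gamma$ with
\[ \gamma=\log(1-\epsilon\tau/t)\,\dlog t-d\big(\tau\Li_2(\epsilon/t)\big) .\]
The form $\gamma$ vanishes wherever $\tau$ is locally $0$ or $1$, and it tends to
zero in $C^1$ with $\epsilon$. Choose a function $\tau'$ on the shell equal to
$0$ for $\abs z\geq2\abs w$ and to $1$ for $\abs w\geq2\abs z$. In the shell,
replace $\Sigma-B$ by $\Sigma_1$ where $\abs z>2\abs w$, by $\Sigma_2$ where
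$\abs w>2\abs z$, and by $\Sigma_1+c\,d(\tau'\gamma)$ on $Z$. On the unit ball,
replace it by $\Sigma_1=\Sigma_2$.

These closed forms agree on overlaps. On $Z$, the imaginary part is symplectic
for small $\epsilon$. On the two other parts of the shell,
$(z,t-\epsilon\tau)$ and $(w,t-\epsilon\tau)$ are Poisson charts. The new divisor
$\{zw=\epsilon\tau\}$ is smooth and homologous to the old one. Once all its nodes
are smoothed, a cycle carries a nowhere zero holomorphic residue, so it has become
an elliptic component.
\end{proof}

For the rest of this section, we assume that this reduction has been made.

\subsection{The relative canonical class}

Choose an almost complex structure $I$ near $D$ which agrees along $D$ with that
of the Poisson charts. Choose a Riemannian metric on $M$ which is Hermitian near
$D$, with fundamental form $\nu$. Recall that a $2$-form $s$ with $s\wedge s>0$
has nowhere zero self-dual part $s^+$, and that its canonical bundle is the
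oriented plane bundle $(s^+)^\perp\subset\wedge^+$. Replacing $s$ by $-s$
reverses the orientation of this bundle.

Near $D$, set
\[ \omega_\theta=\im(e^{i\theta}\Sigma),\qquad\theta\in\RR .\]
By Eq.~\eqref{eq:Sigma}, in the Hermitian metric, $\Sigma$ differs from its
$(2,0)$-part by a relative error which tends to zero along $D$. So, on a small
punctured neighborhood of $D$, the forms $\omega_\theta$ have positive square,
and $(\re\Sigma)^+,\omega^+,\nu$ is a frame of $\wedge^+$. The projection of
$\nu$ then trivializes the canonical bundle of $\omega_\theta$, continuously in
$\theta$. We call this trivialization the \textbf{natural framing}. For
$\theta=0$, it is homotopic to the trivialization given by $\re\Sigma$.

Let $N$ be a sufficiently small compact neighborhood of $D$ with smooth boundary,
and let $W$ be the closure of $M\setminus N$.

\begin{defn}
The \textbf{relative canonical class} $k\in H^2(W,\partial W;\ZZ)$ is the first
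Chern class of the canonical bundle of $(W,\omega)$, relative to the natural
framing.
\end{defn}

The corresponding class for $-\omega=\omega_\pi$ is $-k$. We also write $k$ for
its extension by zero to any closed manifold containing $W$. The number $k^2$
does not depend on that manifold.

\begin{prop}\label{prop:k}
There is an almost complex structure $J$ on $M$, equal to $I$ near $D$, with
$c_1(J)=[D]-k$. Moreover, $k$ vanishes on every irreducible component of $D$, and
\[ k^2=2\chi(M)+3\sigma(M)-D^2 .\]
\end{prop}

\begin{proof}
Define $J$ by the section $s$ of $\wedge^+$ which equals $\omega^+$ on $W$,
interpolates linearly from $\omega^+$ to $\nu$ on a collar of $\partial N$ in
$N$, and equals $\nu$ on the rest of $N$. On the collar, $(\re\Sigma)^+$ is never
parallel to $s$, so it trivializes the canonical bundle of $J$. The relative
Chern class on the side of $W$ is $k$. On the other side, the trivialization is
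the $(2,0)$-part of $\Sigma$, which is locally a smooth nowhere zero section
divided by $f$. So the relative class there is $-[D]$. The two classes have
disjoint supports, and $c_1(J)^2=2\chi+3\sigma$.
\end{proof}

\subsection{Elliptic ends}

\begin{prop}\label{prop:elliptic}
A small punctured tubular neighborhood of an elliptic component $T$ fibers over
an annulus, with $\omega$-symplectic tori as fibers. On each fiber, the natural
framing is homotopic to the framing defined by a translation invariant frame of
the torus and a frame of the base.
\end{prop}

\begin{proof}
Identify a neighborhood of $T$ with a disc bundle $q$ in its complex normal
bundle. Let $r$ be the radius and $\vartheta$ a connection form. By
Section~\ref{sec:log},
\[ \Sigma=(\dlog r+i\vartheta)\wedge q^*\varpi+q^*\beta+o(1) \]
for some complex $2$-form $\beta$ on $T$. The residue $\varpi$ makes $T$ a flat
torus. Choose a linear map $\ell:T\to S^1$ with connected fibers on which
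$\re\varpi\neq0$. The fibers of $(r,\ell\circ q)$ are tori, on which
$\omega=\vartheta\wedge q^*\re\varpi+o(1)$ is an area form.

Now scale $q^*\beta+o(1)$ down to zero. For small $r$, the fibers remain
symplectic, and $\re\Sigma,\im\Sigma$ continue to span a plane on which the wedge
product is positive definite. So the homotopy class of the framing defined by
$\re\Sigma$ does not change. At the end, $\Sigma$ and the differential of the
fibration have constant coefficients in the coframe
$(\dlog r,\vartheta,\re\varpi,\im\varpi)$. The framing is therefore the one
defined by a frame of the base and the generator of the circle action. This
action is free on each torus, so its generator is a translation invariant vector
field.
\end{proof}

\subsection{Multiple ends}

The next result is the key to the inequality.

\begin{prop}\label{prop:contact}
A multiple component $D'$ has arbitrarily small compact neighborhoods whose
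boundary $Y$, oriented as the boundary of the complement, carries a complex
$1$-form $\lambda$ with the following property. For every $\theta$, the form
$\alpha_\theta=\im(e^{i\theta}\lambda)$ satisfies
\[ \alpha_\theta\wedge d\alpha_\theta>0,\qquad
\alpha_\theta\wedge\omega_\theta>0\qquad\text{on }Y .\]
In particular, $\alpha_0$ is joined to $\alpha_\pi=-\alpha_0$ by a path of
contact forms.
\end{prop}

\begin{proof}
Let $u$ be the logarithmic norm of $\Sigma$. Near a smooth point of multiplicity
$a+1$, it is comparable to $\abs z^{-a}$. Near a node with multiplicities
$a+1,b+1$, it is comparable to $\abs z^{-a}\abs w^{-b}$.

Cover $D'$ by finitely many open sets $U_j$: one around each entire tail, one
around each remaining node, and Poisson charts at the other points. We arrange
that the overlaps stay away from the tails and the nodes. On each
$U_j\setminus D$, we shall construct a complex $2$-form $\Sigma_j$, a complex
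$1$-form $\lambda_j$ and a real function $\psi_j$ tending to $+\infty$ along $D$,
with the following properties, uniformly in $\theta$.
\begin{enumerate}
\item We have $\Sigma_j=\Sigma+o(u)$, $d\lambda_j=\Sigma+o(u)$, $\lambda_j=O(u)$
and $d\psi_j=O(1)$. The form $\im(e^{i\theta}\Sigma_j)$ has an inverse which is
$O(1/u)$.
\item The vector field $X_j$ defined by
$\iota_{X_j}\im(e^{i\theta}\Sigma_j)=\im(e^{i\theta}\lambda_j)$ satisfies
$d\psi_j(X_j)\geq\delta$, for a constant $\delta>0$.
\item On overlaps, along a branch $\{z=0\}$ of multiplicity $a+1\geq2$,
\[ \lambda_j=-\tfrac1a\,\iota_{z\partial_z}\Sigma+o(u),\qquad
\psi_j=-\log\abs z+O(1) .\]
\end{enumerate}
By Eq.~\eqref{eq:Euler}, condition (c) does not depend on the chart. Note also
that, if $\Sigma_j$ has type $(2,0)$ and $\lambda_j=\iota_V\Sigma_j$ with $V$ of
type $(1,0)$, then $X_j=V+\bar V$ for every $\theta$.

\emph{Smooth points of multiplicity $a+1\geq2$.} Take
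\[ \Sigma_j=dz\wedge dw/f,\qquad V=-\tfrac1a\,z\partial_z,\qquad
\lambda_j=\iota_V\Sigma_j,\qquad\psi_j=-\log\abs z .\]
Since $u\to\infty$, we have $B=o(u)$. Moreover,
$d\lambda_j=L_V\Sigma_j=(1+O(\abs z))\Sigma_j$ and $d\psi_j(X_j)=1/a$.

\emph{Nodes with $a,b\geq1$.} Take
$\Sigma_j=dz\wedge dw/f=Fz^{-a}w^{-b}\,\dlog z\wedge\dlog w$, where $F$ is a
holomorphic unit. Put $x=-\log\abs z$ and $y=-\log\abs w$, and shrink the chart
so that $x,y\geq1$. Take
\[ V=-\frac{x\,z\partial_z+y\,w\partial_w}{ax+by},\qquad
\lambda_j=\iota_V\Sigma_j,\qquad\psi_j=x+y .\]
The coefficients $x/(ax+by)$ and $y/(ax+by)$ are bounded, and their differentials
are $O(1/(x+y))$. We have $V(z^{-a}w^{-b})=z^{-a}w^{-b}$, and
$V(F)=O(1/(x+y))$ because $x\abs z$ and $y\abs w$ are bounded. Hence
$d\lambda_j=\Sigma_j+o(u)$. Moreover,
$d\psi_j(X_j)=(x+y)/(ax+by)\geq1/\max(a,b)$. On an overlap, one of $x,y$ is
bounded and the other tends to infinity, which gives (c).

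\emph{Tails.} The residue $\varpi$ on a tail $S$ has a single pole, of order two.
Thus $\varpi=dv$ for an isomorphism $v:S\to\CP^1$ sending the node to $\infty$.
Choose a Poisson chart at the node with $S=\{z=0\}$, $D_\red=\{zw=0\}$ and
$v=1/w$ on $S$. Then $\Sigma-B=(1+zF)\,\dlog z\wedge d(1/w)$ with $F$
holomorphic. Replacing $z$ by $z\exp\int_0^zF\,dz$, we may assume that $F=0$.

Extend $v$ smoothly to a neighborhood of $S$, so that $v=1/w$ near the node. By
Eq.~\eqref{eq:overlap}, the local equations of $S$ differ by smooth units. Since
$S\cap\{v\neq\infty\}$ is contractible, they can be glued, after multiplication
by units, to a function $z_0$ on $\{v\neq\infty\}$ which equals $zv^n$ near the
node, for some $n\in\ZZ$. By Section~\ref{sec:log},
\[ \Sigma=\dlog z_0\wedge dv+v^*\beta+o(u) \]
for a smooth $2$-form $\beta$ on $\CP^1$. As $H^{0,1}(\CP^1)=0$, there is a
smooth function $g$ on $\CP^1$ with $\bar\partial g\wedge dv=\beta$. Replacing
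$z_0$ by $e^{g(v)}z_0$ removes $\beta$. Choose a smooth function $h:\CC\to\CC$
equal to $-v$ near $0$ and to $nv$ near $\infty$, and take
\begin{gather*}
\Sigma_j=\dlog z_0\wedge dv,\qquad\lambda_j=-v\,\dlog z_0+d(h(v)),\\
\psi_j=-\epsilon\log\abs{z_0}+\tfrac12(1+\epsilon n)\log(1+\abs v^2) ,
\end{gather*}
with $\epsilon>0$ small. Then $d\lambda_j=\Sigma_j$. Near the node,
\[ \lambda_j=-v\,\dlog z+O(1),\qquad
\psi_j=-\epsilon\log\abs z-\log\abs w+O(1) .\]
So (a) holds, and (c) holds along the double branch $\{w=0\}$. The term $d(h(v))$
contributes to $X_j$ a Hamiltonian vector field tangent to the fibers of $v$,
which are Lagrangian. Thus $dv(X_j)=v$ everywhere. The function
$\dlog\abs{z_0}(X_j)$ is bounded independently of $\epsilon$, and it equals $-1$
for $v$ near $0$. Therefore
\[ d\psi_j(X_j)=-\epsilon\,\dlog\abs{z_0}(X_j)
+(1+\epsilon n)\frac{\abs v^2}{1+\abs v^2} \]
has a positive lower bound if $\epsilon$ is small. This is (b).

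\emph{Patching.} Let $(\tau_j)$ be a smooth partition of unity near $D'$
subordinate to $(U_j)$, and set $\lambda=\sum\tau_j\lambda_j$ and
$\psi=\sum\tau_j\psi_j$. Since $d\tau_j=O(1)$ and $\sum d\tau_j=0$, properties
(a) and (c) give $\lambda=\lambda_j+o(u)$ on the support of $\tau_j$, together
with
\[ d\lambda=\Sigma+o(u),\qquad d\psi=O(1) .\]
Define $X_\theta$ by $\iota_{X_\theta}\omega_\theta=\alpha_\theta$, so that
$X_\theta=X_j+o(1)$ on the support of $\tau_j$. On overlaps,
$X_\theta=-\frac1a(z\partial_z+\bar z\partial_{\bar z})+o(1)$, whence
$d\tau_j(X_\theta)=o(1)$. As the differences $\psi_i-\psi_j$ are bounded, we get
$d\psi(X_\theta)\geq\delta/2$ near $D'$. Consequently,
\[ d\psi\wedge\alpha_\theta\wedge\omega_\theta
=\tfrac12\,d\psi(X_\theta)\,\omega_\theta^2 \]
is at least a positive constant times $u^2$ times the logarithmic volume form.
It differs from $d\psi\wedge\alpha_\theta\wedge d\alpha_\theta$ by $o(u^2)$. The
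neighborhoods $D'\cup\{\psi\geq c\}$, for $c$ large, thus have the required
property.
\end{proof}

\section{The obstruction}

In this section, we close off the ends of the symplectic locus, prove the
inequality, and apply it.

\subsection{The inequality}

\begin{thm}\label{thm:main}
Let $M$ be a closed connected four-manifold with a type-changing generalized
complex structure $\module$, possibly twisted. Then $M$ contains $e\geq0$
disjoint smoothly embedded spheres of self-intersection $-1$ such that
\[ 2\chi(M)+3\sigma(M)+e\ \geq\ c_1(\module)^2 .\]
In particular, $2\chi(M)+3\sigma(M)\geq c_1(\module)^2$ if $M$ contains no such
sphere.
\end{thm}

\begin{rmk}
The inequality is sharp by Example~\ref{ex:MC}. For symplectic structures, it
holds unless $M$ is a blow-up of a ruled surface over a curve of genus at least
two \cite{T3,Liu}. There is no such exception when the type changes.
\end{rmk}

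Apply Proposition~\ref{prop:reduce}. Take $N$ to be the union of small tubes
around the elliptic components and of the neighborhoods constructed in
Proposition~\ref{prop:contact}. Then $N\setminus D$ is a collar, since $r$ and
$\psi$ have no critical points there. So $W$ is connected. It is also disjoint
from the exceptional curves, and hence embeds in the original manifold. In view
of Proposition~\ref{prop:k}, Theorem~\ref{thm:main} follows from the next
statement, which is proved in Section~\ref{sec:proof}.

\begin{thm}\label{thm:W}
The interior of $W$ contains $e\geq0$ disjoint smoothly embedded spheres
$E_1,\dots,E_e$ such that $E_i^2=k\cdot E_i=-1$ and $k^2\geq-e$.
\end{thm}

\subsection{Symplectic caps}

Let $C$ be a compact oriented four-manifold with boundary. By Poincar\'e-Lefschetz
duality, the restriction $H^2(C;\RR)\to H^2(\partial C;\RR)$ is onto as soon as
$H_1(\partial C;\RR)\to H_1(C;\RR)$ is zero. We use this fact twice.

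\begin{lem}\label{lem:toruscap}
Along the boundary component of $W$ surrounding an elliptic component $T$, one
can attach a compact manifold $C_T$, and extend $\omega$ symplectically over it,
so that:
\begin{enumerate}
\item there is a Lefschetz fibration $p:C_T\to S_T$ by symplectic tori, where
$S_T$ is a surface of genus one with one boundary circle;
\item $b^+(C_T)\geq2$;
\item the canonical class of $C_T$, relative to the natural framing, is a
multiple of the class $F_T$ of a fiber.
\end{enumerate}
\end{lem}

\begin{proof}
Start from the torus fibration of Proposition~\ref{prop:elliptic}, over a closed
annulus adjacent to $W$. The positive Dehn twists $t_1,t_2$ about two dual circles
generate $SL_2(\ZZ)$ as a monoid, because $(t_1t_2)^6=1$. So the fibration
extends to a Lefschetz fibration over a disc, with irreducible fibers, whose
vanishing cycles span the first homology of the fiber. Take its fiber sum with
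the trivial fibration $T^2\times T^2\to T^2$, and call the result $C_T$. Products
of circles in the new handle of the base with circles in the fiber give two
hyperbolic pairs in $H_2(C_T)$. This proves (b).

We have $H_1(C_T)\cong H_1(S_T)$, and $\partial S_T$ is null-homologous in $S_T$.
Hence $\omega$ extends from the collar to a closed form $\zeta$ on $C_T$. We now
use the Thurston-Gompf construction \cite[Theorem~10.2.18]{GS}. Near each fiber,
choose a closed form $\zeta+d\gamma_i$ which is positive on the fibers and is a
standard K\"ahler form near the critical points. Over the annulus, take
$\gamma_i=0$. With a partition of unity $(\tau_i)$ on $S_T$, set
\[ \zeta'=\zeta+d\sum(\tau_i\circ p)\gamma_i .\]
This form is positive on the fibers, and we can arrange that it equals $\omega$
over a smaller annulus. Let $\mu\geq0$ be a $2$-form on $S_T$ which vanishes near
$\partial S_T$ and is positive outside a still smaller annulus. Here the fibers
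are oriented by $\omega$, and the base accordingly. Then $\zeta'+c\,p^*\mu$ is
symplectic for large $c$; where $\zeta'=\omega$, its square is
$\omega^2+2c\,\omega\wedge p^*\mu>0$. This proves (a).

The canonical bundle of a Lefschetz fibration of genus one with irreducible
fibers is the pullback of a line bundle on the base, namely the tensor product of
$T^*S_T$ with the bundle of invariant holomorphic differentials on the fibers. By
Proposition~\ref{prop:elliptic}, the natural framing differs from a pulled back
framing by a map $\partial C_T\to S^1$ which is null-homotopic on the fibers. Such
a map is homotopic to a pullback from $\partial S_T$. So the relative canonical
class comes from $H^2(S_T,\partial S_T)$, which proves (c).
\end{proof}

\begin{lem}\label{lem:contactcap}
Every closed cooriented contact three-manifold $Y$ is the concave boundary of a
compact symplectic manifold $(C,\omega_C)$ such that
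$H^2(C;\RR)\to H^2(Y;\RR)$ is onto and each component of $C$ has $b^+\geq2$.
\end{lem}

\begin{proof}
We may assume that $Y$ is connected. To a piece of its symplectization, attach
Weinstein handles \cite{Weinstein} along Legendrian knots which span
$H_1(Y;\RR)$. Attach two more along knots of Thurston-Bennequin number at least
two lying in disjoint Darboux balls; these create two disjoint surfaces of
positive self-intersection. Finally, close the convex boundary of this cobordism
by a concave filling, which exists for every closed contact three-manifold
\cite{EH}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:W}}\label{sec:proof}

Attach the caps $C_T$ to $W$, and call the resulting symplectic manifold
$(W',\omega')$. Its boundary $Y$ surrounds the multiple components and may be
empty. Relative to the natural framing, the canonical classes of $\omega'$ and
$-\omega'$ are $k'$ and $-k'$, where
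\[ k'=k+\sum_Tn_TF_T \]
for some integers $n_T$. The tori $F_T$ are disjoint from each other and from
$W$, and they have self-intersection zero. Hence $k'^2=k^2$.

Let $C$ be a cap for $(Y,\ker\alpha_0)$ as in Lemma~\ref{lem:contactcap}. After
multiplying all the $\alpha_\theta$ by one positive function, we may assume that
$\omega_C=d(s\alpha_0)$ on a collar $[1,1+\epsilon)\times Y$ of $\partial C$. For
large $R$, set
\[ X=W'\cup\big([0,R]\times Y\big)\cup C ,\]
where the coordinate $t\in[0,R]$ is continued into $C$ by $t=Rs$. We identify
these manifolds for different $R$ by stretching the neck. Since
$D\neq\emptyset$, at least one cap is present, and so $b^+(X)\geq2$.

\begin{lem}\label{lem:two}
For large $R$, there are smooth families of symplectic forms $\Omega_R^+$ and
$\Omega_R^-$ on $X$, which induce the same orientation and restrict to $\omega'$
and $-\omega'$ on $W'$. Their cohomology classes and canonical classes are
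\[ [\Omega_R^\pm]=\pm a+Rb,\qquad K^\pm=\pm k'+k_0 ,\]
where $a$, $b$ and $k_0$ do not depend on $R$.
\end{lem}

\begin{proof}
If $Y$ is empty, take $\Omega^\pm_R=\pm\omega'$. Otherwise, let $\eta$ be the
restriction of $\omega$ to $Y$. Since $\alpha_0\wedge\eta>0$, the neighborhood
theorem for hypersurfaces gives a collar $(-\epsilon,0]\times Y$ in $W'$ on which
$\omega'=\eta+d(t\alpha_0)$. As $\alpha_0\wedge(\eta+t\,d\alpha_0)>0$ for all
$t\geq0$, the same formula defines a symplectic form on the neck. Extend $\eta$
from the collar of $C$ to a closed form $\tilde\eta$ on $C$.

Choose a function $\theta(t)$ equal to $\pi$ for $t\leq t_0$ and to $0$ for
$t\geq t_1$, with $t_0$ large and $\abs{t\theta'(t)}$ small everywhere. For
$R>2t_1$, define
\[
\begin{array}{c|ccc}
 & W' & [0,R]\times Y & C\\ \hline
\Omega_R^+ & \omega' & \eta+d(t\alpha_0) & \tilde\eta+R\omega_C\\
\Omega_R^- & -\omega' & -\eta+d(t\alpha_{\theta(t)}) & -\tilde\eta+R\omega_C
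\end{array}
\]
These forms are smooth and closed, because $\alpha_\pi=-\alpha_0$. They are
symplectic on $C$ for large $R$. On the neck, $\Omega^-_R=-\Omega^+_R$ for
$t\leq t_0$, while for $t\geq t_0$ the form
\[ (\Omega_R^-)^2=2\,dt\wedge
\big(\alpha_\theta+t\theta'\,\partial_\theta\alpha_\theta\big)
\wedge\big(t\,d\alpha_\theta-\eta\big) \]
is positive by the choice of $\theta(t)$.

The half-difference of the two forms equals $\omega'$ on $W'$ and $\tilde\eta$ on
$C$. On the neck, it equals $\eta$ plus the differential of a $1$-form which is
independent of $R$ and vanishes for $t\geq t_1$. So its class $a$ is independent
of $R$. The half-sum equals $0$ on $W'$, $\frac12d(t\alpha_0+t\alpha_{\theta(t)})$
on the neck, and $R\omega_C$ on $C$. So its class is $Rb$, where $b$ is the
extension by zero of $[(\omega_C,\alpha_0)]\in H^2(C,\partial C;\RR)$.

For a nondegenerate form which is positive on the plane field
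$\ker\alpha_\theta$ along a copy of $Y$, the symplectic complement of
$\ker\alpha_\theta$ is trivialized by a vector pointing in the direction of
increasing $t$. The canonical bundle is thus identified, canonically up to
homotopy, with the dual of $\ker\alpha_\theta$. This applies to $\omega_\theta$ by
Proposition~\ref{prop:contact}. So the natural framings trivialize the bundles
$\ker\alpha_\theta$ continuously in $\theta$, and hence trivialize the canonical
bundles of $\Omega^\pm_R$ on the whole neck. On $W'$, the resulting relative
classes are $\pm k'$. On $C$, both forms are homotopic to $\omega_C$ through
nondegenerate forms positive on $\ker\alpha_0$, and both framings are the one
with $\theta=0$. So the two relative classes on $C$ are equal, and we call them
$k_0$.
\end{proof}

By Theorem~\ref{thm:Taubes}(a), $K^-$ is a basic class of $X$. Apply
Lemma~\ref{lem:basic} to $(X,\Omega_R^+)$ and $\kappa=K^-$, for one large value of
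$R$. Since $\frac12(K^+-K^-)=k'$, we obtain pairwise orthogonal exceptional
classes $E_1,\dots,E_e$ such that
\begin{equation}\label{eq:E}
k^2=k'^2\geq-e,\qquad k'\cdot E_i=-1,\qquad K^-+2E_i\text{ is basic.}
\end{equation}
It remains to represent these classes by spheres in $W$.

\begin{lem}\label{lem:area}
The area $[\Omega_R^+]\cdot E_i$ does not depend on $R$.
\end{lem}

\begin{proof}
For all large $R$, the class $E_i$ has a holomorphic representative for an almost
complex structure tamed by $\Omega_R^+$. So $(a+Rb)\cdot E_i>0$, and
$b\cdot E_i\geq0$. On the other hand, Theorem~\ref{thm:Taubes}(b), applied to
$\Omega_R^-$ and the basic class $K^-+2E_i$, gives $(-a+Rb)\cdot E_i\leq0$ for
all large $R$. Hence $b\cdot E_i=0$.
\end{proof}

We are now in a position to finish the argument.

\begin{proof}[Proof of Theorem~\ref{thm:W}]
We choose an almost complex structure $J$ tamed by $\Omega_R^+$ which keeps the
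spheres out of the caps.

The coordinate $s=t/R$ identifies $([R/2,R]\times Y)\cup C$ with a fixed compact
manifold $\widehat C$. On it, $\Omega^+_R/R$ converges to the symplectic form
which extends $\omega_C$ by $d(s\alpha_0)$. Fix $J$ on $\widehat C$ compatible
with this limit. For large $R$, it is tamed by $\Omega_R^+$. By the monotonicity
lemma, a nonconstant closed $J$-curve passing through a point of $C$ then has
$\Omega_R^+$-area at least $cR$, where $c>0$ is independent of $R$ and of the
extension of $J$ to $X$. Using Lemma~\ref{lem:area}, fix $R$ such that $cR$
exceeds the areas of all the $E_i$.

In each $S_T$, choose an open disc $\Delta_T$ which contains the critical values
and whose closure avoids $\partial S_T$, and set $A_T=S_T\setminus\Delta_T$. Fix
a complex structure on $A_T$. Using the splitting of the tangent bundle into the
fibers and their symplectic complements, choose a compatible $J$ on
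$p^{-1}(A_T)$ for which $p$ is holomorphic. No nonconstant $J$-sphere meets the
interior of $p^{-1}(A_T)$. Indeed, it cannot lie in a smooth torus fiber. So its
composition with $p$ would give a proper nonconstant holomorphic map from a domain
in $\CP^1$ to the interior of $A_T$. This is impossible, because $A_T$ has genus
one.

Extend $J$ to a tame almost complex structure on $X$, generic on the interior $U$
of $W\cup([0,R/2]\times Y)$. Represent $E_i$ by a connected union of $J$-spheres.
This curve avoids $C$ and the interior of each $p^{-1}(A_T)$. In particular,
$F_T\cdot E_i=0$, so $k\cdot E_i=-1$ by Eq.~\eqref{eq:E}. The curve must therefore
meet $W$. Being connected, it lies in $W\cup([0,R]\times Y)$.

Each of its nonconstant components meets $U$. Indeed, $J$ is tamed by an exact
form on $[R/2,R]\times Y$, and a $J$-sphere in $\partial C_T$ would lie in a torus
fiber. By transversality \cite{MS}, the underlying simple spheres all have
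$c_1\geq1$. Since $c_1(E_i)=1$, the curve is a single simple sphere. It is
embedded by the adjunction formula, and the spheres for different $i$ are
disjoint by positivity of intersections. Finally, shrinking the neck moves all
these spheres by an isotopy into the interior of $W$.
\end{proof}

\subsection{Manifolds without generalized complex structures}

Suppose that $M$ is oriented, with $b_1=1$, $b^+=0$ and $b_2=n$. Then
\begin{equation}\label{eq:VII}
\chi=n,\qquad\sigma=-n,\qquad2\chi+3\sigma=-n .
\end{equation}
By Donaldson's theorem \cite{Donaldson}, $H^2(M;\ZZ)$ modulo torsion has a basis
$e_1,\dots,e_n$ with $e_i\cdot e_j=-\delta_{ij}$. A characteristic class has odd
coefficients in this basis. Hence the characteristic classes of square $-n$ are
the classes $\sum\pm e_i$.

\begin{prop}\label{prop:VII}
Assume that $M$ carries a type-changing generalized complex structure, and that
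$b_1=1$ and $b^+=0$ for the induced orientation. Then every class
$h\in H^2(M;\ZZ)$ with $h^2=-1$ pulls back nontrivially under some map from $S^2$
or $T^2$ to $M$.
\end{prop}

\begin{proof}
The hypotheses persist under blowing up, and the conclusion descends under
blowing down. So we may make the reduction of Proposition~\ref{prop:reduce}. For
the spheres of Theorem~\ref{thm:W},
\[ \Big(k-\sum E_i\Big)^2=k^2+e\geq0 .\]
The intersection form is negative definite, so $k=\sum E_i$. By
Proposition~\ref{prop:k} and Eq.~\eqref{eq:VII}, after changing the signs of the
basis vectors,
\[ c_1(J)=[D]-\sum E_i=e_1+\dots+e_n .\]
Let $S$ be an irreducible component of $D$, of geometric genus $g$ and class
$\sum a_ie_i$. It is an immersed $J$-holomorphic curve, so adjunction gives
\[ 2g-2\ \leq\ S^2-c_1(J)\cdot S=-\sum a_i(a_i-1)\ \leq\ 0 .\]
Thus $c_1(J)$ is an integral combination of classes of spheres and tori. Since
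$h=\pm e_i$ for some $i$, we have $h\cdot c_1(J)\neq0$. So $h$ is nonzero on one
of them.
\end{proof}

A \textbf{fake projective plane} is a compact complex surface $P$, other than
$\CP^2$, with the Betti numbers of $\CP^2$. Such surfaces exist \cite{Mumford},
and they are quotients of the unit ball in $\CC^2$ \cite{Yau}. We write
$\overline P$ for $P$ with the opposite orientation.

\begin{thm}\label{thm:none}
Let $P$ be a fake projective plane. Let $Q$ be a closed oriented four-manifold
with $b_1(Q)=b^+(Q)=0$ and $b_2(Q)$ even, for instance $S^4$ or
$2m\overline{\CP}{}^2$. Then every closed smooth four-manifold $M$ homotopy
equivalent to
\[ \overline P\ \#\ (S^1\times S^3)\ \#\ Q \]
admits an almost complex structure, but admits no generalized complex structure,
for any twisting $3$-form.
\end{thm}

\begin{proof}
Orient $M$ by the homotopy equivalence. Then $b_1=1$, $b^+=0$, and $n=b_2$ is
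odd. The class $w_2(M)$ has an integral lift. Adding to it twice a suitable class,
we obtain a lift equal to $\sum e_i$ modulo torsion, whose square is
$-n=2\chi+3\sigma$. By Wu's criterion \cite[Section~1.4]{GS}, $M$ is almost
complex.

Let $h\in H^2(M;\ZZ)$ be the pullback of a generator of $H^2(P;\ZZ)$ modulo
torsion, so that $h^2=-1$. The manifold $P$ is compact and negatively curved. So
it is aspherical, and the abelian subgroups of $\pi_1(P)$ are trivial or infinite
cyclic. Every map from $S^2$ or $T^2$ to $P$ therefore factors through a circle up
to homotopy. Hence $h$ vanishes on all spheres and tori in $M$.

Suppose that $M$ has a generalized complex structure of odd type. The components
$\zeta$ of degree one of the sections of $\module$ span a line subbundle
$L\subset T^*_\CC M$, with $\zeta\wedge\bar\zeta\neq0$. Thus $TM$ is the sum of
the oriented plane bundles $\ker\zeta$ and $L^*$. The components of degrees zero
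and two of Eq.~\eqref{eq:int} show that $d\zeta=\gamma\wedge\zeta$ for some
$\gamma$. By a partition of unity, the forms $\gamma$ can be taken to be the
connection forms of a connection on $L$. Since $d\gamma\wedge\zeta=0$, we get
$c_1(L)^2=0$; this is Bott's vanishing argument. As the intersection form is
definite, $c_1(L)$ is torsion. Then $\chi(M)=0$, contrary to Eq.~\eqref{eq:VII}.

Suppose now that $M$ has a structure of even type. The orientation which it
induces satisfies $\chi+\sigma\equiv0\pmod4$. Indeed, this congruence holds for
almost complex manifolds and is invariant under blowing up, so
Proposition~\ref{prop:k} gives it in the type-changing case as well. Since $n$ is
odd, the induced orientation is the one we chose. The structure is not
type-changing, by Proposition~\ref{prop:VII}. It is not of type $0$ everywhere,
since a symplectic manifold has $b^+>0$.

So $M$ is a complex surface, and it is not algebraic. We use the Enriques-Kodaira
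classification \cite[Chapter~VI]{BHPV}. If the Kodaira dimension is $0$ or $1$,
the minimal model has $c_1^2=0$, and hence $b_2=0$ by Eq.~\eqref{eq:VII}. Then
$H_2(M;\mathbb Q)$ is spanned by spheres, which contradicts the property of $h$.
Thus the Kodaira dimension is $-\infty$. Every connected finite cover of $M$ is
again a nonalgebraic surface of Kodaira dimension $-\infty$, so it is of class VII
and has $b_1=1$. But $\pi_1(P)$ is an infinite, finitely generated linear group,
so it has a subgroup of finite index $d\geq2$. The corresponding cover of
$\overline P\#(S^1\times S^3)\#Q$ has $d$ summands $S^1\times S^3$, and therefore
$b_1\geq2$. This contradiction completes the proof.
\end{proof}

\end{document}
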